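\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rad}{\operatorname{rad}}
\renewcommand{\hom}{\operatorname{Hom}}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[Islands in Dehn surgery space]{Islands in the Dehn surgery space of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented hyperbolic three-manifold. We show that $M$ contains infinitely many simple closed geodesics along which its metric cannot be deformed to the complete structure of the complement. In the space of structures of Dehn surgery type, the metric of $M$ lies in a tiny connected component, whose shape can be prescribed. We also find in $M$ infinitely many hyperbolic knots whose Dehn surgery space is not star-like, which disproves a conjecture of Cooper, Hodgson and Kerckhoff. The proof rests on exponential mixing and on a variation formula for the cross ratio of two almost parallel strands when a third one passes between them.
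\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a closed oriented hyperbolic three-manifold, let $K\subset M$ be a knot with meridian $\mu$, and put $N=M\setminus K$. If $N$ is hyperbolic, Thurston \cite{Thurston} deforms its complete structure into incomplete ones, whose singularities are said to be of Dehn surgery type. Each structure of this type has a coefficient in $H_1(\partial N;\R)/\pm1$, see Definition~\ref{def:structure}. Together with $\infty$, the coefficients of all these structures form the \emph{hyperbolic Dehn surgery space} of $N$. The coefficient $\frac{2\pi}{\alpha}\mu$ corresponds to a cone structure on $M$ of angle $\alpha$ along $K$. Neumann and Zagier \cite{NZ} studied the volume near $\infty$, Hodgson \cite{Hodgson} found a formula for its variation, and Pitsch and Porti \cite{PP} extended that formula to representations in $\mathrm{SL}_n(\C)$. A variation formula compares structures that are joined by a path, so one wants to know which structures are so joined.

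Cooper, Hodgson and Kerckhoff \cite[Chapter~5]{CHK} conjectured the simplest answer. The coefficient should map the space of structures diffeomorphically onto its image, and Dehn surgery space should be star-like with respect to the rays from infinity to the origin, hence connected. In particular, any simple closed geodesic of $M$ could be drilled out by decreasing the cone angle from $2\pi$ to $0$. Kojima \cite{Kojima} proved that cone angles at most $\pi$ can always be decreased to $0$. Hodgson and Kerckhoff proved local rigidity for angles at most $2\pi$ \cite{HK98}, carried out the drilling for geodesics shorter than a universal constant \cite{HK05}, and showed that Dehn surgery space contains a neighborhood of $\infty$ of universal normalized size \cite{HK08}. In the opposite direction, Yoshida \cite{Yoshida} found a link with several components and a path of decreasing angles along which the singular locus runs into itself.

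Here we show that the conjectured picture fails for knots, and that it fails inside every $M$. Denote by $\cH(N)$ the space of incomplete structures of Dehn surgery type on $N$. For such a structure, let $H(\mu)$ be the complex length of the meridian, taken with nonnegative imaginary part. It equals $i\alpha$ for a cone structure of angle $\alpha$, and it tends to $0$ at the complete structure.

\begin{theorem}\label{thm:main}
Let $Q\subset\C$ be a bounded open convex polygon, no side of which is horizontal or lies on a line through $0$. For every small $\eta>0$ there are a knot $K\subset M$ and an open and closed subset $\cO\subset\cH(M\setminus K)$ with the following properties.
\begin{enumerate}
\item The function $u=H(\mu)-2\pi i$ maps $\cO$ homeomorphically onto a star-shaped domain $\Omega_\eta\subset\C$, and $\eta^{-2}\Omega_\eta$ converges to $Q$ as $\eta\to0$.
\item If $0\in Q$, then $K$ is a simple closed geodesic and $\cO$ contains the restriction of the metric of $M$.
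\item If $0\notin Q$, then no structure on $M\setminus K$ has coefficient $\mu$.
\end{enumerate}
The closed geodesic homotopic to $K$ has length comparable to $\log(1/\eta)$.
\end{theorem}

Convergence means that $\eta^{-2}\Omega_\eta$ eventually contains any compact subset of $Q$ and lies in any neighborhood of $\overline Q$. We call $\cO$ an \emph{island}.

\begin{corollary}\label{cor:drill}
For every $\varepsilon>0$, the manifold $M$ contains infinitely many simple closed geodesics $K$ such that $|H(\mu)-2\pi i|<\varepsilon$ along every path in $\cH(M\setminus K)$ that starts at the metric of $M$. Hence the cone angle along $K$ cannot be decreased continuously from $2\pi$ to $2\pi-\varepsilon$. The space $\cH(M\setminus K)$ is disconnected.
\end{corollary}

\begin{corollary}\label{cor:star}
The manifold $M$ contains infinitely many knots with hyperbolic complement whose hyperbolic Dehn surgery space is not star-like.
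\end{corollary}

Corollary~\ref{cor:drill} is about the space of structures, and Corollary~\ref{cor:star} is about the set of coefficients. The proof of the latter uses a cone angle slightly greater than $2\pi$. We do not prove that the set of coefficients can be disconnected. By Corollary~\ref{cor:drill}, it is disconnected in our examples unless the coefficient fails to be a homeomorphism onto its image.

The shore of an island consists of collisions of the knot with itself. To force one, we need to know how the distance between two strands varies with $u$. This derivative receives a contribution from every part of a long knot, and in general we cannot compute it. However, two almost parallel strands are moved in almost the same way by the rest of the knot. If exactly one further strand passes between them, its meridian accounts for their relative motion, up to a negligible error. Each such configuration confines $u$ to a half-plane of our choice, and we use one for each side of $Q$.

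The paper is arranged as follows. Section~\ref{sec:structures} contains the definitions and the results that we quote. In Section~\ref{sec:geodesics} we build closed geodesics that contain the required configurations and otherwise keep away from themselves. The use of exponential mixing to join frames is borrowed from Kahn and Markovic \cite{KM}. A by-product is that $M$ has infinitely many simple closed geodesics; see \cite{Kuhlmann} for earlier work on that question, on which we claim no priority. In Section~\ref{sec:reps} we deform the holonomy, with estimates that are linear in the length of the knot and independent of its tube radius. The variation formula is proved in Section~\ref{sec:variation}. Lastly, in Section~\ref{sec:islands} we realize the representations by hyperbolic structures and prove the theorem.

\section{Structures of Dehn surgery type}\label{sec:structures}

\subsection{Set-up and notation}

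The group $G=\mathrm{SL}_2(\C)$ acts on the upper half-space $\HH^3=\C\times(0,\infty)$. We write $j=(0,1)$ and $a_u=\operatorname{diag}(e^{u/2},e^{-u/2})$, and we let $A$ be the line from $0$ to $\infty$. Lines are always oriented. For a line $x=hA$, let $\Theta(x,u)=ha_uh^{-1}$ be the screw motion of complex length $u$ about $x$. It is holomorphic in $u$ and in the endpoints of $x$. We lift the holonomy of $M$ and write $M=\Gamma\backslash\HH^3$ with $\Gamma\subset G$.

Elements of $G$ are compared in a matrix norm, and lines are compared through their endpoints, in the visual metric at $j$. Two of them are close \emph{as seen from} a point $y$ if they become close after an isometry that moves $y$ to $j$. The positive constants $c$, $C$ and those implied by $O(\cdot)$ may change from line to line. They depend on $M$ and $Q$, but never on $\eta$.

The \emph{cross ratio} of two lines is $\chi=\zeta/\xi$, in coordinates where the first is $A$ and the second goes from $\zeta$ to $\xi$. It equals $\tanh^2(\delta/2)$, where $\delta$ is their complex distance. Thus two distinct lines meet exactly when $\chi$ is a negative real number.

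The universal cover of $\HH^3\setminus A$ is $(0,\infty)\times\C$, with cylindrical coordinates $r$ and $w=t+i\phi$ and with metric $dr^2+\cosh^2r\,dt^2+\sinh^2r\,d\phi^2$.

\begin{definition}\label{def:structure}
A \emph{standard end} of radius $R$ is the quotient of $(0,R)\times\C$ by a lattice of translations of $\C$. A \emph{structure of Dehn surgery type} on $N$ is a hyperbolic metric for which the end of $N$ has a neighborhood isometric to a standard end, with $r\to0$ at the end. The lattice defines a linear isomorphism $H\colon H_1(\partial N;\R)\to\C$, up to sign. The \emph{coefficient} of the structure is $\pm H^{-1}(2\pi i)$.
\end{definition}

The space $\cH(N)$ consists of these structures up to isotopy. The \emph{tube radius} $\rad(X)$ of a structure $X$ is the supremum of the radii of its standard ends. For $0<r<\rad(X)$, removing the standard end of radius $r$ leaves a compact core. A structure $X'$ is near $X$ if $\rad(X')>r$ and, after an isotopy, the two cores coincide and carry $C^\infty$-close metrics. The choice of $r$ is irrelevant, because a standard end is determined by its lattice.

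\begin{lemma}\label{lem:topology}
Limits in $\cH(N)$ are unique, and $\rad$ is locally bounded away from $0$. The conjugacy class of the holonomy is continuous and locally injective on $\cH(N)$.
\end{lemma}

\begin{proof}
The assertions on $\rad$ and on continuity follow from the definition. If a sequence has two limits, their cores of a small radius are both smooth limits of the cores of the sequence. By the Arzel\`a--Ascoli theorem they are isometric, in the isotopy class of the identity, and the isometry extends over the standard ends.

By the Ehresmann--Thurston theorem \cite[I.1.7]{CEG}, two sufficiently close structures with conjugate holonomies are related, on a slightly smaller core, by an isometric embedding close to the inclusion. This embedding preserves the developed distance to the peripheral axis, which is $r$. So it also extends over the ends.
\end{proof}

\subsection{Some known results}\label{subsec:known}

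Besides Mostow rigidity and Anosov's closing lemma, we use the following facts.
\begin{enumerate}
\item[(A)] The group $H^1(\Gamma;\mathfrak{sl}_2(\C))$ vanishes \cite{Weil}.
\item[(B)] If $\rho\colon\pi_1N\to G$ is irreducible and does not map the peripheral subgroup into $\{\pm1\}$, then every component of $\hom(\pi_1N,G)$ through $\rho$ has dimension at least $4$; see \cite{Thurston} and \cite[Proposition~3.2.1]{CS}.
\item[(C)] If $M$ has a hyperbolic cone structure singular along $K$, of any positive angle, then $N$ has a complete hyperbolic structure of finite volume \cite{Kojima}. In that case $\cH(N)$ contains structures with $H(\mu)$ arbitrarily close to $0$ \cite{Thurston}.
\item[(D)] Let $m$ be the Haar probability measure on $\Gamma\backslash G$. There is an integer $q$ such that, for all smooth $f,f'$ and all $k\in G$,
\[
\Big|\int f(x)f'(xk)\,dm-\int f\,dm\int f'\,dm\Big|\le Ce^{-c\,d(j,kj)}\|f\|_{C^q}\|f'\|_{C^q}.
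\]
This is exponential mixing \cite{Moore}, combined with the Cartan decomposition of $k$.
\end{enumerate}

\section{Closed geodesics with prescribed crossings}\label{sec:geodesics}

\subsection{Gates}\label{subsec:gates}

Let $\Pi_t$ be the plane orthogonal to $A$ at $a_tj$. We also write $t$ for the function on $\HH^3$ whose levels are these planes.

\begin{definition}
Let $\psi\in(0,\pi)$ and $\tau\in\R\setminus\{0\}$. The \emph{model gate} of type $(\psi,\tau)$ consists of three lines:
\begin{itemize}
\item $b^+=A$;
\item $b^-$, which goes from $-\eta e^{-i\eta\tau}$ to $1/\eta$;
\item $b^\times$, which lies in $\Pi_1$ and crosses the segment from $b^+\cap\Pi_1$ to $b^-\cap\Pi_1$ at its midpoint, with angle $\psi$.
\end{itemize}
\end{definition}

At a point $(z,y)$ of the line from $\zeta$ to $\xi$, the number $z/y$ is a positive linear combination of $\zeta$ and $1/\overline\xi$, as one sees in the hyperboloid model. Its modulus is the hyperbolic sine of the distance to $A$. For $b^-$ and $|t|\le\frac45\log(1/\eta)$, the two coefficients are $e^{-t}$ and $e^t$, up to factors $1+O(\eta^2e^{2|t|})$. Thus $z/y$ is approximately $\eta(e^t-e^{-t-i\eta\tau})$. The lines $b^\pm$ are disjoint, they are $O(\eta^2)$ apart at $t=0$, and they are at least $c\eta$ apart where $|t|\ge1/8$. The line $b^\times$ stays at distance at least $c\eta$ from both, and goes from $-a+O(\eta)$ to $a+O(\eta)$, where $a=e^{1+i\psi}$.

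Consider two disjoint arcs that are graphs over $|t|\le1/2$ and lie within $o(\eta)$ of $b^+$ and $b^-$. The position of the second relative to the first starts near the negative real axis and ends near the positive one. We say that their crossing has sign $+1$ if it makes half a turn clockwise, and $-1$ if it makes half a turn anticlockwise. By the description of $z/y$ above, \emph{for two lines this is the sign of $\Im\chi$}. For the model gate $\chi=-\eta^2e^{-i\eta\tau}$, so the sign is that of $\tau$.

\subsection{Close encounters are rare}

Let $I=\{a_tj\mid -1\le t\le1\}$.

\begin{lemma}\label{lem:rare}
Let $0<\varepsilon<1$.
\begin{enumerate}
\item The set $E_\varepsilon$ of pairs $(\Gamma h,\Gamma h')$ such that $d(\gamma hI,h'I)<\varepsilon$ for some $\gamma\in\Gamma$ has measure at most $C\varepsilon$.
\item For every $k\in G$, the set of points $\Gamma h$ such that $d(\gamma hI,hkI)<\varepsilon$ for some $\gamma\in\Gamma\setminus\{1\}$ has measure at most $C\varepsilon^c$. The constants do not depend on $k$.
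\end{enumerate}
\end{lemma}

\begin{proof}
The lines that meet the $\varepsilon$-neighborhood of $I$ have measure $O(\varepsilon)$, by Crofton's formula. Hence $\{g\in G\mid d(gI,I)<\varepsilon\}$ has Haar measure $O(\varepsilon)$, and (1) follows.

For (2), put $R=d(j,kj)$. We show that the measure is bounded both by
\begin{equation}\label{eq:twobounds}
C(\varepsilon+e^{-cR})\qquad\text{and by}\qquad Ce^{CR}\varepsilon^c .
\end{equation}
The second bound proves (2) when $R$ is less than a small multiple of $\log(1/\varepsilon)$, and the first proves it otherwise.

Let $\varepsilon\le\varepsilon_1\le1$. Take a partition of unity on $\Gamma\backslash G$ by $O(\varepsilon_1^{-6})$ functions $f_\alpha$, supported in balls of radius $\varepsilon_1$ and with $C^q$-norms $O(\varepsilon_1^{-q})$. Add up the functions $f_\alpha(x)f_\beta(x')$ whose support meets $E_\varepsilon$. The sum equals $1$ on $E_\varepsilon$, is at most $1$, and vanishes off $E_{C\varepsilon_1}$. By (1) and (D),
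\[
m\{x\mid (x,xk)\in E_\varepsilon\}\le C\varepsilon_1+C\varepsilon_1^{-12-2q}e^{-cR}.
\]
A suitable choice of $\varepsilon_1$ gives the first bound.

For the second, let $h$ range over a fixed compact ball $G_0\subset G$ with $\Gamma G_0=G$. Only the $O(e^{2R})$ elements $\gamma$ with $d(j,\gamma j)\le R+C$ can occur. Fix one of them, $\gamma\ne1$, and put $J=\operatorname{diag}(1,-1)$ and
\[
\Phi(h)=\tfrac12\tr\big(\operatorname{Ad}(h^{-1}\gamma h)J\cdot\operatorname{Ad}(k)J\big).
\]
This is the hyperbolic cosine of the complex distance between $\gamma hA$ and $hkA$. So $|\Im\Phi|\le2\varepsilon$ on the set to be measured. It is also a polynomial of degree at most $4$ in the entries of $h$. We claim that
\begin{equation}\label{eq:nonconstant}
\sup_{G_0}|\Im\Phi|\ge ce^{-CR}.
\end{equation}

Let $\lambda$ be the complex length of $\gamma$. Its real part lies between the systole of $M$ and $R+C$, and the axis of $\gamma$ passes within $R+C$ of $j$. Hence, using elements $h$ of norm at most $Ce^{CR}$, we can move the axis of $h^{-1}\gamma h$ to each of the lines $(0,\infty)$, $(1,\infty)$, $(0,1)$, $(-1,1)$. The corresponding values of $\operatorname{Ad}(h^{-1}\gamma h)J-J$ are
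\[
0,\qquad \pm2(1-e^{\lambda})E_{12},\qquad \pm2(1-e^{-\lambda})E_{21},\qquad (\cosh\lambda-1)J+Y,
\]
where $E_{12},E_{21}$ are elementary matrices and $Y$ is off-diagonal of norm $O(e^R)$. The last three vectors form a triangular basis of $\mathfrak{sl}_2(\C)$, with diagonal entries bounded away from $0$. Since $\|\operatorname{Ad}(k)J\|\ge c$, two of the four values of $\Phi$ differ by at least $ce^{-CR}$. Now the oscillation of the imaginary part on $G_0$ is a norm on the finite-dimensional space of holomorphic polynomials of degree at most $4$ on $G$, modulo constants. Such polynomials grow at most like $\|h\|^4$, so \eqref{eq:nonconstant} follows.

In finitely many Bruhat charts covering $G_0$, the function $\Im\Phi$ is a real polynomial of bounded degree, up to a fixed nonvanishing factor. The Remez inequality \cite{BG} says that on a ball such a polynomial $P$ satisfies $|P|\le s\sup|P|$ on a set of measure at most $Cs^c$. By \eqref{eq:nonconstant}, each $\gamma$ therefore contributes at most $Ce^{CR}\varepsilon^c$. Summing over $\gamma$ gives the second bound in \eqref{eq:twobounds}.
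\end{proof}

\subsection{The geodesic and the knot}\label{subsec:knot}

\begin{proposition}\label{prop:geodesic}
Fix types $(\psi_1,\tau_1),\dots,(\psi_n,\tau_n)$. For every small $\eta$ there is a simple closed geodesic $L\subset M$, of length $\ell$ comparable to $\log(1/\eta)$, whose preimage $\tL\subset\HH^3$ contains triples of lines $(b_i^+,b_i^-,b_i^\times)$, $1\le i\le n$, with the following properties.
\begin{enumerate}
\item After an isometry, $b_i^+=A$, and $b_i^-$, $b_i^\times$ are $O(\eta^{10})$-close to the lines of the model gate of type $(\psi_i,\tau_i)$.
\item The $3n$ passages of $L$ through these gates are more than $10\log(1/\eta)$ apart along $L$.
\item Two lines of $\tL$ at distance less than $\eta^{1/4}$ belong to a $\Gamma$-translate of one of the triples.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g,g'$ be independent random elements of the $\eta^{10}$-ball about $1\in G$, with a smooth density of $C^q$-norm $O(\eta^{-C})$. Let $p(y,y')$ be the density of $yga_Tg'$ at $y'$, with respect to $m$. It is a correlation as in (D), between the densities of $yg$ and $y'g'^{-1}$. Therefore $|p-1|\le1/2$ if $T=C_0\log(1/\eta)$ and $C_0\ge10$ is large.

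Choose $x_1,\dots,x_n\in\Gamma\backslash G$ independently with law $m$. For each $i$ take three bounded elements $k\in G$ that map $A$ to the three lines of the $i$-th model gate. Order the resulting $3n$ frames $x_ik$ cyclically, and insert two more independent frames of law $m$ between consecutive ones. For each consecutive pair $y,y'$ in this cycle, independently choose $(g,g')$ conditioned on $yga_Tg'=y'$. Call the segment $\{yga_t\mid0\le t\le T\}$ a \emph{step}. The $9n$ steps form a closed broken geodesic with jumps $O(\eta^{10})$. By the closing lemma, it is $O(\eta^{10})$-close to a closed geodesic $L$ in the unit tangent bundle. This gives (1) and (2).

Regard the steps as the edges of a graph, whose vertices are the $x_i$ and the inserted frames. This graph has no cycle of length less than $3$, so any one or two steps form a forest. Their joint law thus has density at most $4$ with respect to the following law: each component of the forest has an independent vertex of law $m$, and all the increments $g,g'$ are independent of each other and of these vertices. Indeed, the density is the product of the factors $1/p$, and $m$ is invariant under right translation.

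Cut the steps into segments of length at most $2$, and take two of these segments. If their steps have no common vertex, call the pair \emph{bad} when some lifts to $\HH^3$ come within $2\eta^{1/4}$ of each other. If the steps are equal or have a common vertex, use the same definition but disregard the pairs of lifts attached to the same lift of that vertex. Under the comparison law, the frames of the two segments are independent in the first case. In the second case, given the increments, they have the form $x$, $xk$ with $x$ of law $m$. By Lemma~\ref{lem:rare}, a pair is bad with probability $O(\eta^c)$. There are $O(T^2)$ pairs, so for small $\eta$ some outcome has no bad pair.

For this outcome, suppose that two different lifts of the parametrized curve $L$ come within $\eta^{1/4}$. Then they contain steps attached to the same lifted vertex. As the lifts are different, they are two of the three lines of a gate. This proves (3), and it also shows that $L$ is primitive. The three lines of a gate are pairwise disjoint, so $L$ is simple.
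\end{proof}

Two lines of a gate are within $\eta^{1/4}$ of each other only at distance less than $\log(1/\eta)$ from its center. So (2) and (3) have the following consequence, in the coordinates of (1):
\begin{equation}\label{eq:isolated}
\begin{gathered}
\text{no line of $\tL$ other than $b_i^\pm$ and $b_i^\times$ comes within $\eta^{1/4}$}\\
\text{of the part $|t|\le\log(1/\eta)$ of $b_i^+$.}
\end{gathered}
\end{equation}

Now fix signs $\sigma_1,\dots,\sigma_n$. For each $i$ with $\sigma_i\tau_i<0$, push the arc $|t|\le1/8$ of $b_i^-$ across $b_i^+$, replacing it by two geodesic segments at distance $O(\eta^2)$ from it. This turns $L$ into a knot $K$ whose crossing at the $i$-th gate has sign $\sigma_i$. If $\sigma_i\tau_i>0$ for all $i$, then $K=L$. We keep this knot for the rest of the paper, and write $\tK$ for its preimage in $\HH^3$.

\section{The curve of representations}\label{sec:reps}

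\subsection{Generators and words}

Let $\pi=\pi_1N$ and let $\rho_0\colon\pi\to\Gamma$ be the natural surjection. The universal cover $\tN$ has a $\rho_0$-equivariant projection $P\colon\tN\to\HH^3\setminus\tK$. Viewing $N$ as the interior of the knot exterior, we call the boundary components of $\tN$ \emph{peripheral components}. Each of them, $\beta$, has a right-handed meridian $m(\beta)\in\pi$. It also determines a line $x_0(\beta)$ of $\tL$, the one with the same endpoints as the component of $\tK$ below $\beta$.

\begin{definition}
A \emph{decorated representation} is a triple $(\rho,x,u)$, where $\rho\colon\pi\to G$ is a homomorphism, $x$ is a $\rho$-equivariant map from peripheral components to lines, and $u\in\C$ satisfies $\rho(m(\beta))=\Theta(x(\beta),u)$ for all $\beta$.
\end{definition}

Thus $(\rho_0,x_0,0)$ is a decorated representation.

Choose a base point $o$ very close to $j$ and in general position with respect to $\tK$, and a lift $\tilde o\in\tN$. Let $D$ be slightly greater than the diameter of $M$, and let $T_0$ be a large constant, fixed below. Let $B_0$ and $B$ be the balls about $o$ of radii $2D+1$ and $T_0+4D+5$, and put $S=\{\gamma\in\Gamma\mid\gamma o\in B\}$. We may assume that $S$ does not depend on the small perturbation of $o$. For $T_0$ large, $\Gamma$ is presented by the generators $S$ and the relations $\gamma\cdot\gamma'=\gamma\gamma'$ among them.

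For $\gamma\in S$, let $[\gamma]\in\pi$ be the class of the segment from $o$ to $\gamma o$. For $p\in\tK\cap B$ such that $[o,p)$ misses $\tK$, let $\beta(p)$ be the peripheral component reached from $\tilde o$ along $[o,p)$, and put $m(p)=m(\beta(p))$. Only finitely many $\beta(p)$ occur.

\begin{lemma}\label{lem:words}
Let a path in $B\setminus\tK$ go from $o$ to $\gamma o$ and consist of a bounded number of segments. Then its class is $w[\gamma]$, where $w$ is a product of $O(\ell)$ elements $m(p)^{\pm1}$. The elements $[\gamma]$ and $m(p)$ generate $\pi$.
\end{lemma}

\begin{proof}
Close the path with the segment from $\gamma o$ to $o$, and cone the loop from $o$. This gives a bounded number of geodesic triangles in $B$, which we may assume to be in general position. The ball $B$ meets $O(\ell)$ of the segments that make up $\tK$, and each of them pierces each triangle at most once. The boundary of a triangle is the product of the elements $m(p)^{\pm1}$ over its piercing points, in the order in which they are seen from $o$.

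For the last assertion, cut a polygonal loop into pieces of length at most $1$, and join each cut point to a point of $\Gamma o$ at distance less than $D$. This writes the loop as a product of elements of the above form.
\end{proof}

\subsection{Deforming the holonomy}

\begin{proposition}\label{prop:curve}
There is $c_0>0$, independent of $\eta$, such that $(\rho_0,x_0,0)$ belongs to a holomorphic family of decorated representations $(\rho_u,x_u,u)$, $|u|<c_0/\ell$, with the following properties.
\begin{enumerate}
\item The matrices $\rho_u([\gamma])$ and the lines $x_u(\beta(p))$ are $O(\ell|u|)$-close to their values at $u=0$.
\item Every representation close enough to $\rho_u$ is conjugate to some $\rho_{u'}$ with $u'$ close to $u$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Sigma\subset G^S$ be a small complex submanifold of codimension $3$ through $(\gamma)_{\gamma\in S}$, transverse to the conjugation orbits. By (A), the map
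\[
(g_\gamma)\longmapsto(g_\gamma\, g_{\gamma'}\,g_{\gamma\gamma'}^{-1})_{\gamma,\gamma',\gamma\gamma'\in S}
\]
is an immersion on $\Sigma$. After shrinking $\Sigma$, it is bi-Lipschitz onto its image. Let $\cU$ be the set of decorated representations such that $|u|<c_0/\ell$, $(\rho([\gamma]))\in\Sigma$, and each $x(\beta(p))$ is at distance less than $\delta_0$ from $x_0(\beta(p))$. We first choose $T_0$, then $\Sigma$ and $\delta_0$, and then $c_0$.

\emph{Step 1: a Lipschitz estimate.} Take two points $(\rho,x,u)$ and $(\rho',x',u')$ of $\cU$. Let $\Delta$ be the largest of the distances between $\rho([\gamma])$ and $\rho'([\gamma])$, or between $x(\beta(p))$ and $x'(\beta(p))$. We claim that
\begin{equation}\label{eq:lipschitz}
\Delta\le C\ell|u-u'|.
\end{equation}

Each $\rho(m(p))$ is within $Cc_0/\ell$ of the identity, and within $C(|u-u'|+c_0\Delta/\ell)$ of $\rho'(m(p))$. So if $w$ is a word as in Lemma~\ref{lem:words}, then $\rho(w)$ is within $Cc_0$ of the identity and
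\[
\|\rho(w)-\rho'(w)\|\le CE,\qquad\text{where } E=\ell|u-u'|+c_0\Delta .
\]
Each $[\gamma][\gamma'][\gamma\gamma']^{-1}$ is such a word. By the choice of $\Sigma$, it follows that $\|\rho([\gamma])-\rho'([\gamma])\|\le CE$.

Next let $p\in\tK\cap B_0$. Move forward a distance $T_0$ along $\tK$ to a generic point $p'$, and choose $\gamma$ with $d(\gamma o,p')<D$. Then $\gamma\in S$ and $p_1=\gamma^{-1}p'\in B_0$. Apply Lemma~\ref{lem:words} to the path through $o$, $p$, $p'$, $\gamma o$, pushed slightly off $\tK$. We get
\begin{equation}\label{eq:step}
\beta(p)=w[\gamma]\,\beta(p_1).
\end{equation}
At the final endpoint of $x_0(\beta(p_1))$, the derivative of $\gamma$ has modulus $O(e^{-T_0})$, with a constant that depends only on $D$. Fix $T_0$ so that it is less than $1/4$. If $\Sigma$, $\delta_0$ and $c_0$ are small, then $\rho(w[\gamma])$ contracts distances by $1/2$ on the $\delta_0$-neighborhood of that endpoint. Writing $\xi(p)$ and $\xi'(p)$ for the final endpoints of $x(\beta(p))$ and $x'(\beta(p))$, we obtain
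\[
d(\xi(p),\xi'(p))\le\tfrac12\,d(\xi(p_1),\xi'(p_1))+CE .
\]
Taking the maximum over $p\in\tK\cap B_0$ bounds these distances by $2CE$. Moving backward along $\tK$ does the same for the initial endpoints.

For a general $p\in\tK\cap B$ there is $\gamma\in S$ with $p_1=\gamma^{-1}p\in B_0$: take $\gamma o$ within $D$ of the point of $[o,p]$ at distance $D$ from $p$. The path through $o$, $p$, $\gamma o$ gives a relation of the form \eqref{eq:step}, and hence the bound $CE$ for $p$ as well. Thus $\Delta\le CE$, which implies \eqref{eq:lipschitz} when $c_0$ is small.

\emph{Step 2: the dimension of $\cU$.} Iterate \eqref{eq:step} inside $B_0$ until a peripheral component $\beta$ recurs. This produces an element of the stabilizer of $\beta$ whose image contracts at the final endpoint of $x(\beta)$. That image is loxodromic with axis $x(\beta)$. The stabilizer is abelian, so every representation near $\rho$ has a unique nearby decoration, which depends holomorphically on it. Hence $\cU$ is locally the analytic subset of $\hom(\pi,G)$ cut out by the three equations of $\Sigma$. Its representations are irreducible, because $\Sigma$ is small. By (B), it has dimension at least $1$ at every point.

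\emph{Step 3: conclusion.} By \eqref{eq:lipschitz}, the holomorphic function $u$ is injective on $\cU$. By Step~2 it is therefore open. Applying \eqref{eq:lipschitz} with $(\rho_0,x_0,0)$ shows that the data $\rho([\gamma])$ and $x(\beta(p))$ stay within $Cc_0$ of their initial values. For $c_0$ small they cannot approach the boundary of the conditions that define $\cU$. Thus $u$ is proper over the disc $|u|<c_0/\ell$, and it is a homeomorphism onto this disc. Its inverse is continuous, and holomorphic off a discrete set, hence holomorphic. Property (1) is \eqref{eq:lipschitz}. Property (2) holds because $\Sigma$ is transverse to the orbits.
\end{proof}

\subsection{Charts}

Call a path in $\HH^3\setminus\tK$, or a lift of it to $\tN$, \emph{short} if it is piecewise geodesic and both its length and its number of segments are bounded independently of $\eta$. The constants below depend on these bounds. A \emph{chart} at $y\in\tN$ is an isometry
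\[
f=\rho_u(g)\rho_0(g)^{-1},
\]
where $g\tilde o$ is joined to $y$ by a short path. If $f$ is a chart at $y$, then $\rho_u(g')f\rho_0(g')^{-1}$ is a chart at $g'y$. So the local isometries $f\circ P$ are permuted $\rho_u$-equivariantly.

\begin{corollary}\label{cor:charts}
Let $f$ be a chart at $y$. The following hold as seen from $P(y)$.
\begin{enumerate}
\item If a short path joins $y$ to $y'$ and $f'$ is a chart at $y'$, then $f^{-1}f'$ is $O(\ell|u|)$-close to the identity.
\item If a short path joins $y$ to a peripheral component $\beta$, then $f^{-1}x_u(\beta)$ is $O(\ell|u|)$-close to $x_0(\beta)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By equivariance we may assume that $f$ is defined by $g=1$. Suppose that a short path joins $\tilde o$ to $g'\tilde o$. The subdivision used in Lemma~\ref{lem:words} writes $g'$ as a product of a bounded number of elements $w[\gamma]$. Hence $\rho_u(g')$ is $O(\ell|u|)$-close to $\rho_0(g')$, which gives (1). In (2) we have $\beta=g'\beta(p)$ for some such $g'$, and Proposition~\ref{prop:curve} applies.
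\end{proof}

\section{Variation of the crossings}\label{sec:variation}

Fix a gate of type $(\psi,\tau)$, use its coordinates, and drop the index $i$. Let $K^\pm$ be the components of $\tK$ that follow $b^\pm$. For $|t|\le\frac12\log(1/\eta)$, let the \emph{rung} $\varrho_t$ be the segment of $\Pi_t$ from $K^+$ to $K^-$. The rungs have length $O(\eta^{1/2})$. By \eqref{eq:isolated}, the strip formed by their interiors meets $\tK$ only once. There $b^\times$ crosses it transversally, at a value $t_\times=1+O(\eta)$.

Lift $\varrho_0$ to $\tN$, where it joins two peripheral components $\beta^+$ and $\beta^-$. Lift the other rungs by sliding the initial point continuously along $\beta^+$. For $t<t_\times$ the lifts end on $\beta^-$. As $t$ increases to $t_\times$ they run into a peripheral component $\beta^\times$ above $b^\times$, and for $t>t_\times$ they end on
\begin{equation}\label{eq:jump}
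\beta'=m(\beta^\times)^{\pm1}\beta^- .
\end{equation}
The exponent is given by the direction in which $b^\times$ crosses the strip. In particular it does not depend on $\tau$, $\sigma$ or $\eta$. Let $\chi(u)$ be the cross ratio of $x_u(\beta^+)$ and $x_u(\beta^-)$.

\begin{proposition}\label{prop:variation}
Put $\kappa=\mp\frac12e^{-1-i\psi}$, with the sign opposite to that in \eqref{eq:jump}. Uniformly for $z$ in bounded subsets of $\C$,
\[
\frac{\chi(\eta^2z)+\eta^2}{\eta^3}=i\tau-\kappa z+O(\ell\eta^{1/4}).
\]
\end{proposition}

\begin{proof}
We first work on the whole disc $|u|<c_0/\ell$, decreasing $c_0$ if necessary. Let $n_0=\lfloor\frac12\log(1/\eta)\rfloor$. For each integer $k$ with $|k|\le n_0$, choose a point $y_k$ on the lift of $\varrho_k$, very close to its initial point, and a chart $f_k$ at $y_k$. Consecutive points are joined by short paths, which run along $K^+$ and make at most one turn about it.

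By Corollary~\ref{cor:charts}, the lines $f_0^{-1}x_u(\beta^+)$ and $f_0^{-1}x_u(\beta^\times)$ are $O(\ell|u|)$-close to $b^+$ and $b^\times$. So we can compose the lines and the charts with an isometry, holomorphic in $u$, after which $x_u(\beta^+)=A$ and the final endpoint of $x_u(\beta^\times)$ is constant. The chart $f_0$ is then $O(\ell|u|)$-close to the identity. Write $x_u(\beta^-)=(\zeta,\xi)$ and $x_u(\beta')=(\zeta',\xi')$. We claim that
\begin{equation}\label{eq:holder}
|\zeta(u)|=O(\eta^{1/4})\quad\text{and}\quad|1/\xi'(u)|=O(\eta^{1/4})\qquad\text{for }|u|<c_0/\ell .
\end{equation}

Put $q_k=f_k(P(y_k))$. By Corollary~\ref{cor:charts}, each $q_k$ lies within $O(c_0)$ of $A$, and $t(q_{k+1})-t(q_k)=1+O(c_0)\ge1/2$. As $t(q_0)=O(1)$, the point $q_{-n_0}$ has Euclidean height $O(e^{-n_0/2})=O(\eta^{1/4})$. Seen from $P(y_{-n_0})$, the initial endpoints of $b^+$ and $b^-$ are $O(\eta^{1/2})$-close. The rung joins $y_{-n_0}$ to both $\beta^+$ and $\beta^-$. By the corollary again, $\zeta(u)$ is $O(c_0)$-close to $0$ as seen from $q_{-n_0}$. This gives the first bound in \eqref{eq:holder}. The second follows in the same way at $y_{n_0}$, whose rung ends on $\beta'$.

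The functions in \eqref{eq:holder} are holomorphic. By the Schwarz lemma they differ from their values at $0$ by $O(\ell\eta^{1/4}|u|)$. At $u=0$ both $(\zeta,\xi)$ and $(\zeta',\xi')$ equal $b^-$. So for $u=\eta^2z$,
\[
\zeta=-\eta+i\tau\eta^2+O(\ell\eta^{9/4}),\qquad 1/\xi'=\eta+O(\ell\eta^{9/4}).
\]

For these values of $u$, the line $x_u(\beta^\times)$ goes from $-a+O(\eta)$ to $a+O(\eta)$, where $a=e^{1+i\psi}$. In the coordinate $v$ inverse to the standard one on $\C$, the screw motions about the line from $-a$ to $a$ are generated by the vector field $\frac{1-a^2v^2}{2a}\,\partial_v$. By \eqref{eq:jump} we have $\xi=\Theta(x_u(\beta^\times),\mp u)\,\xi'$, and hence
\[
1/\xi=1/\xi'+\kappa u+O(\eta|u|)=\eta+\kappa z\eta^2+O(\ell\eta^{9/4}).
\]
Multiplying by $\zeta$ gives the formula.
\end{proof}

\section{The islands}\label{sec:islands}

As $\psi$ runs through $(0,\pi)$, the level lines of $\Im(\kappa z)$ take all non-horizontal directions. We can therefore choose one type $(\psi_i,\tau_i)$ and one sign $\sigma_i$ for each side of $Q$, with $\tau_i\neq0$, so that
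\[
Q=\{z\in\C\mid\sigma_i(\tau_i-\Im(\kappa_iz))>0\text{ for all }i\}.
\]
Let $K$ be the knot built from these data in Subsection~\ref{subsec:knot}. Then $K=L$ if and only if $0\in Q$. Fix a disc $|z|<R_Q$ that contains $\overline Q$, and define
\[
\Omega_\eta=\{u\in\C\mid |u|<R_Q\eta^2\text{ and }\sigma_i\Im\chi_i(u)>0\text{ for all }i\}.
\]

By Proposition~\ref{prop:variation} and Cauchy's estimates, the functions $\eta^{-3}\Im\chi_i(\eta^2z)$ converge in $C^1$ to $\tau_i-\Im(\kappa_iz)$. Hence $\eta^{-2}\Omega_\eta$ converges to $Q$, and for small $\eta$ some $\Im\chi_i$ vanishes at each boundary point of $\Omega_\eta$. Along a ray from a fixed point of $Q$, each function $\sigma_i\Im\chi_i(\eta^2z)$ has negative derivative at every zero in the disc. So $\Omega_\eta$ is star-shaped.

\subsection{Building the structures}

\begin{proposition}\label{prop:structures}
For small $\eta$ there is a continuous map $X\colon\Omega_\eta\to\cH(N)$ such that $X(u)$ has holonomy $\rho_u$ and $H(\mu)=2\pi i+u$. The tube radius of $X(u)$ tends to $0$ as $u$ tends to $\partial\Omega_\eta$. If $K=L$, then $X(0)$ is the metric of $M$.
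\end{proposition}

\begin{proof}
We construct a developing map, first near the crossings, then along the knot, and finally everywhere. Put $\epsilon=\ell\eta^2$ and $r_1=\eta^{3/2}$, so that $\ell|u|=O(\epsilon)$ and $\epsilon\ll r_1\ll\eta$. At each gate consider the convex cylinders
\[
Z=\{|t|\le\tfrac12,\ d(\cdot,A)\le\eta^{1/2}\},\qquad Z'=\{|t|\le\tfrac38,\ d(\cdot,A)\le\tfrac12\eta^{1/2}\}.
\]
By \eqref{eq:isolated} and Proposition~\ref{prop:geodesic}(2), the cylinders $Z$ embed disjointly in $M$, and each meets the knot only in $K^+$ and $K^-$. Outside their parts $|t|<1/8$, distinct strands are at least $c\eta$ apart.

\emph{Step 1: moving the knot.} At a given gate, let $y$ be the midpoint of the lifted rung $\varrho_{-1/2}$, let $f$ be a chart at $y$, and put $b_u^\pm=f^{-1}x_u(\beta^\pm)$. These lines are $O(\epsilon)$-close to $b^\pm$, and their cross ratio is $\chi(u)$. As $u\in\Omega_\eta$, they are disjoint and their crossing has sign $\sigma$. Let $d(u)>0$ be their distance.

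Let $K_u$ be a smooth knot that agrees with $b_u^\pm$ in each cylinder $Z$ and is $O(\epsilon)$-close to $L$ in the $C^2$ sense. Its crossings have the same signs as those of $K$. So $K$ is isotopic to $K_u$ through knots whose two strands in $Z$ are disjoint graphs over $t$. Let $V$ and $V'$ be the tubes of radii $r_1$ and $r_1/2$ about the part of $K_u$ that lies outside the regions $|t|<1/4$ of the cylinders. Let $U$ be the union of $V$ and the cylinders $Z$, and let $U'$ be the union of $V'$ and the cylinders $Z'$. The ambient isotopy can be supported at distance at least $r_1/4$ from $M\setminus U'$, and can be taken $O(\epsilon)$-small outside the cylinders $Z'$. We use it to identify $M\setminus K_u$ with $N$. Corollary~\ref{cor:charts} still applies to short paths that avoid its support, and to the radial arcs of $V$ outside the cylinders $Z'$.

\emph{Step 2: the cylinders.} Consider the two planes that contain $b_u^+$ and $b_u^-$ and are orthogonal to their common perpendicular. They bound disjoint half-spaces, at distance $d(u)$. Let $W^\pm$ be the wedge of angle $\pi/2$ with edge $b_u^\pm$ that lies symmetrically in the corresponding half-space. Let $\vartheta$ be a fixed smooth function of the angle about $b_u^\pm$, which increases from $0$ to $1$ across $W^\pm$ and is constant near its faces. Define
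\[
\Psi(v)=\Theta\big(b_u^\pm,u\vartheta(v)\big)\,v\quad\text{for }v\in W^\pm,\qquad \Psi(v)=v\quad\text{elsewhere}.
\]
On crossing $W^\pm$, the branch changes by $\Theta(b_u^\pm,u)$. So $\Psi$ continues to an equivariant map on the universal cover of $\HH^3\setminus(b_u^+\cup b_u^-)$. In cylindrical coordinates about $b_u^\pm$ it reads $(r,w)\mapsto(r,w+u\vartheta(\phi))$ on $W^\pm$. Hence it is an immersion, however small $d(u)$ is.

Any segment from $b_u^+$ to $b_u^-$ lies between the two half-spaces. The group $\pi_1(Z\setminus K_u)$ is generated by the two meridians at the ends of such a segment, and we may take the segment to be the rung through $y$, slightly moved. Therefore $\mathcal D=f\circ\Psi$ is $\rho_u$-equivariant over $Z\setminus K_u$.

Every point of $Z\setminus U'$ is joined to $P(y)$ by a short path in $Z\setminus U'$, and each segment of this path meets each wedge in at most one interval. Such a point is also at distance at least $r_1/2$ from the two lines. By Corollary~\ref{cor:charts}(1), the following holds over $Z\setminus U'$:
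\begin{equation}\label{eq:close}
\begin{gathered}
\text{near each point, $\mathcal D$ is $O(\epsilon)$-close to $f'\circ P$ for a chart $f'$ at that point,}\\
\text{and the differentials of the two maps are $O(\epsilon/r_1)$-close.}
\end{gathered}
\end{equation}

\emph{Step 3: the tube.} Let $(r,s,\phi)$ be Fermi coordinates about $K_u$ near a peripheral component $\beta$, where $s$ is arclength and $\phi\in\R$. Over $V$ we define $\mathcal D$ by a formula
\begin{equation}\label{eq:tube}
(r,s,\phi)\longmapsto(r,w(s,\phi))
\end{equation}
in cylindrical coordinates about $x_u(\beta)$. In $V\cap Z$, the tube about one strand misses the wedge of the other. Indeed, the strand lies outside the other half-space and at distance at least $c\eta$ from the edge of that wedge. So the map of Step~2 already has the form \eqref{eq:tube} there, with $w=\text{const}+s+i\phi+u\vartheta(\phi)$. Here $\vartheta$ is extended so that $\vartheta(\phi+2\pi)=\vartheta(\phi)+1$.

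Cover the rest of $K_u$ by intervals of length at most $1$, with overlaps of definite size. Over each of them, take a chart at a point of $\partial V$ and put
\[
w=\text{const}+s+i\phi+u\phi/2\pi .
\]
By Corollary~\ref{cor:charts}(2), the constant can be chosen so that \eqref{eq:tube} is $O(\epsilon)$-close to this chart, for $\phi$ in an interval of length $2\pi$. We choose it so that the angular coordinates also agree up to $O(\epsilon)$, and we make these choices equivariantly. By Corollary~\ref{cor:charts}(1), the functions $w$ on overlapping intervals, including those of Step~2, differ by functions that are $2\pi$-periodic in $\phi$ and $O(\epsilon)$ in $C^1$. Interpolate them with a partition of unity in $s$, keeping the function of Step~2 in the cylinders. This defines an equivariant map $\mathcal D$ over $U\setminus K_u$, which satisfies \eqref{eq:close} over $U\setminus U'$.

On a tube of radius less than $r_1$ and less than all the numbers $d(u)/2$, the map $\mathcal D$ has the form \eqref{eq:tube} along the whole knot, and $w-(s+i\phi)$ has derivative $O(\epsilon)$. So $w$ is a diffeomorphism of the plane. It conjugates the peripheral group to a lattice of translations, and the meridian to the translation by $2\pi i+u$. With the pulled back metric, this tube is a standard end.

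\emph{Step 4: the rest of $M$.} Cover $M\setminus U'$, with bounded multiplicity, by balls of radius $r_1/10$ centered in $M\setminus U'$. On their lifts to $\tN$ take the maps $f'\circ P$, for charts $f'$ at the centers, chosen equivariantly. Take the center of mass in $\HH^3$ of these maps and of $\mathcal D$. As weights, use a partition of unity with gradients $O(1/r_1)$ that gives weight $1$ to $\mathcal D$ on $U'$. By Corollary~\ref{cor:charts}(1) and \eqref{eq:close}, outside $U'$ the differential of the resulting map is $O(\epsilon/r_1)$-close to an isometry. We have obtained a $\rho_u$-equivariant immersion $\tN\to\HH^3$, and so a structure $X(u)$.

The group elements that define the charts can be chosen independently of $u$, and the other choices can be made continuously in $u$. Hence $X$ is continuous. If $K=L$ and $u=0$, all the maps above equal $P$.

Finally, the common perpendicular of $b_u^+$ and $b_u^-$ is a geodesic of $X(u)$ of length $d(u)$, which leaves the end radially and returns to it radially. So $\rad(X(u))\le d(u)/2$ at every gate. At a boundary point of $\Omega_\eta$ some $\chi_i$ is real and close to $-\eta^2$, so the corresponding distance is $0$.
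\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\cO=X(\Omega_\eta)$. The function $H(\mu)-2\pi i$ is a continuous inverse of $X$, which gives (1). Assertion (2) follows from Proposition~\ref{prop:structures}, and the length estimate from Proposition~\ref{prop:geodesic}.

The set $\cO$ is open. Indeed, by Proposition~\ref{prop:curve}(2), a structure near $X(u)$ has holonomy conjugate to some $\rho_{u'}$ with $u'$ near $u$. By Lemma~\ref{lem:topology} it equals $X(u')$.

The set $\cO$ is closed. Suppose that $X(u_k)$ converges in $\cH(N)$. The tube radii are then bounded away from $0$, so the $u_k$ stay in a compact subset of $\Omega_\eta$. A subsequence converges to some $u\in\Omega_\eta$, and the limit structure is $X(u)$ by Lemma~\ref{lem:topology}.

It remains to prove (3). If $0\notin Q$, then $\sigma_i\tau_i<0$ at some gate. Suppose that a structure on $N$ has coefficient $\mu$. Its completion is a closed hyperbolic manifold, homeomorphic to $M$ by a map that sends $K$ to a geodesic. By Mostow rigidity there is a homeomorphism $h$ of $M$, homotopic to the identity, with $h(K)=L$. Lift $h$ to a map of $\HH^3$ at bounded distance from the identity. View $\HH^3$ as a ball in $S^3$, and extend the lift by the identity. The extension maps the components $K^\pm$ at our gate to the lines $b^\pm$ with the same endpoints.

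Close up both pairs by the same two disjoint arcs outside the ball. The two links have equal linking numbers, since an orientation preserving homeomorphism relates them. On the other hand, straightening $K^+\cup K^-$ to $b^+\cup b^-$ makes the two components cross exactly once, because $b^+$ and $b^-$ are close only near this gate. So the linking numbers differ by $1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:drill}]
Take $Q=\{|\Re z|+|\Im z|<1\}$ and $\eta$ small. A path that starts at the metric of $M$ stays in $\cO$, where $|H(\mu)-2\pi i|\le2\eta^2$. By (C), the space $\cH(N)$ also contains structures with $H(\mu)$ near $0$, so it is disconnected. The geodesics are infinite in number because $\ell\to\infty$ as $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:star}]
Take $Q=\{|\Re z|+|\Im z-1|<1/2\}$. For small $\eta$, the structure $X(i\eta^2)$ is a cone structure of angle $\alpha=2\pi+\eta^2$. By (C), the complement $N$ is hyperbolic. Its Dehn surgery space contains $\frac{2\pi}{\alpha}\mu$. By Theorem~\ref{thm:main}(3) it does not contain $\mu$, which lies between that point and $\infty$ on the same ray.
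\end{proof}

\subsection{Comparison with other deformation results}

On an island the tube radius is $O(\eta^2)$, so the drilling theorems of \cite{HK05,HK08}, which need a tube of definite size, do not apply. The local rigidity of \cite{HK98} does apply, and it agrees with the fact that $u$ is a coordinate. The holonomy extends holomorphically to the much larger disc $|u|<c_0/\ell$; only the geometric structure degenerates.

A small square centered at $-i$ gives cone structures of angle less than $2\pi$ whose angle can be moved continuously neither up to $2\pi$ nor down to $0$. So the bound $\pi$ in Kojima's deformation theorem \cite{Kojima} cannot be replaced by $2\pi$, even for a connected singular locus. The degeneration is of the kind found by Yoshida \cite{Yoshida}. In his example it obstructs a particular path of angles, whereas here it obstructs every path, including those that leave the cone structures.

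Ge \cite{Ge} has shown that the complete structure of $N$ always has a geometric ideal triangulation. Futer, Purcell and Schleimer \cite{FPS} have found closed manifolds with geodesics about which there is no positive spun triangulation. The obstruction in Corollary~\ref{cor:drill} does not involve triangulations, so no change of triangulation along a path can remove it.

Along cone structures, Hodgson's formula says that the derivative of the volume with respect to the angle is minus half the length of the singular locus. For the geodesics of Corollary~\ref{cor:drill}, cone deformations of $M$ therefore change the volume only by $O(\ell\eta^2)$, and the formula cannot be integrated along geometric structures from $M$ to the complete structure. Beyond the shore of the island, one needs a formula for the volume of representations, such as that of \cite{PP}.

Our geodesics are long and specially chosen. We do not know whether a typical long closed geodesic lies on an island, nor whether a shortest geodesic can always be drilled by decreasing its cone angle.

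\begin{thebibliography}{99}

\bibitem{BG} Yu.~A. Brudnyi and M.~I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 344--355.

\bibitem{CEG} R.~D. Canary, D.~B.~A. Epstein and P.~Green, \emph{Notes on notes of Thurston}, London Math. Soc. Lecture Note Ser. \textbf{111}, Cambridge Univ. Press, 1987, 3--92.

\bibitem{CHK} D.~Cooper, C.~D. Hodgson and S.~P. Kerckhoff, \emph{Three-dimensional orbifolds and cone-manifolds}, MSJ Memoirs \textbf{5}, Mathematical Society of Japan, 2000.

\bibitem{CS} M.~Culler and P.~B. Shalen, \emph{Varieties of group representations and splittings of 3-manifolds}, Ann. of Math. \textbf{117} (1983), 109--146.

\bibitem{FPS} D.~Futer, J.~S. Purcell and S.~Schleimer, \emph{Hyperbolic manifolds without positive spun triangulations}, arXiv:2607.08473.

\bibitem{Ge} H.~Ge, \emph{Geometric ideal triangulations of hyperbolic 3-manifolds}, arXiv:2609.27635.

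\bibitem{Hodgson} C.~D. Hodgson, \emph{Degeneration and regeneration of geometric structures on three-manifolds}, Ph.D. thesis, Princeton University, 1986.

\bibitem{HK98} C.~D. Hodgson and S.~P. Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. \textbf{48} (1998), 1--59.

\bibitem{HK05} C.~D. Hodgson and S.~P. Kerckhoff, \emph{Universal bounds for hyperbolic Dehn surgery}, Ann. of Math. \textbf{162} (2005), 367--421.

\bibitem{HK08} C.~D. Hodgson and S.~P. Kerckhoff, \emph{The shape of hyperbolic Dehn surgery space}, Geom. Topol. \textbf{12} (2008), 1033--1090.

\bibitem{KM} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012), 1127--1190.

\bibitem{Kojima} S.~Kojima, \emph{Deformations of hyperbolic 3-cone-manifolds}, J. Differential Geom. \textbf{49} (1998), 469--516.

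\bibitem{Kuhlmann} S.~Kuhlmann, \emph{Geodesic knots in closed hyperbolic 3-manifolds}, Geom. Dedicata \textbf{131} (2008), 181--211.

\bibitem{Moore} C.~C. Moore, \emph{Exponential decay of correlation coefficients for geodesic flows}, Math. Sci. Res. Inst. Publ. \textbf{6}, Springer, 1987, 163--181.

\bibitem{NZ} W.~D. Neumann and D.~Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology \textbf{24} (1985), 307--332.

\bibitem{PP} W.~Pitsch and J.~Porti, \emph{Volumes of $\mathrm{SL}_n(\C)$-representations of hyperbolic 3-manifolds}, arXiv:1704.01321.

\bibitem{Thurston} W.~P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1980.

\bibitem{Weil} A.~Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. \textbf{80} (1964), 149--157.

\bibitem{Yoshida} K.~Yoshida, \emph{Degeneration of 3-dimensional hyperbolic cone structures with decreasing cone angles}, Conform. Geom. Dyn. \textbf{26} (2022).

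\end{thebibliography}

\end{document}
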